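# Cremona groups of rank at least three are not locally residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field, the three birational maps $(x,y,z+1)$, $(x,y,xz)$ and $(y,z,x)$ generate an infinite group with no nontrivial finite quotient. This group is not approximable by finite groups, nor by amenable groups. In every dimension $d\ge 3$, this gives negative answers to Cantat's question on the residual finiteness of finitely generated subgroups of Cremona groups and to Cornulier's question on their approximability. It also settles Cornulier's question on subgroups without infinite linear images, and shows that Selberg's lemma fails in $\mathrm{Cr}_3(\mathbb Q)$. We also construct an infinite finitely generated group of birational diffeomorphisms of the real 3-torus with no nontrivial finite quotient.

## 1. Introduction

The Cremona group $\mathrm{Cr}_d(K)$ is the group of birational transformations of affine $d$-space over a field $K$. Letting maps act trivially on an extra coordinate gives $\mathrm{Cr}_d(K)\subset \mathrm{Cr}_{d+1}(K)$.

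A group $\Gamma$ is *approximable* by a class $\mathcal C$ if, for every finite $S\subset\Gamma$, there are $Q\in\mathcal C$ and an injection $\phi:S\to Q$ such that $\phi(gh)=\phi(g)\phi(h)$ whenever $g,h,gh\in S$. Groups approximable by finite groups are also called LEF. Residually finite groups are LEF.

Malcev [Ma] proved that finitely generated linear groups are residually finite. The following questions ask how much of this survives for birational maps.

1. (Cantat; see [Co1, Question 1.5] and [Co2, Question 1].) For $d\ge2$, is every finitely generated subgroup of $\mathrm{Cr}_d(K)$ residually finite?
2. (Cornulier [Co1, Question 1.5].) For $d\ge2$, is $\mathrm{Cr}_d(K)$ approximable by finite groups?
3. (Cornulier [Co2, Question 3].) Does some $\mathrm{Cr}_d(K)$ contain an infinite finitely generated group all of whose linear representations, over all fields, have finite image?

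### Previous results

- Bass and Lubotzky [BL] proved that finitely generated groups of *automorphisms* of a variety over a field are residually finite.
- Cantat and Xie [CX] proved that, in characteristic zero, groups of birational transformations with Kazhdan's property (T) are residually finite and virtually torsion-free.
- Cornulier [Co1] proved that all Cremona groups are sofic, which is weaker than being LEF. He also constructed a finitely generated non-linear solvable subgroup of $\mathrm{Cr}_2(\mathbb Q)$ [Co2].
- Urech [Ur] proved that finitely generated simple groups of birational transformations of a surface are finite.

To my knowledge, Questions 1 and 2 were open for every $d\geq 2$, and no example as in Question 3 was known.

### New results

A group has the *Haagerup property* if it has a metrically proper affine isometric action on a Hilbert space. Countable amenable groups have this property [CCJJV].

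**Theorem A.** *Let $K$ be any field, and let $G\subset\mathrm{Cr}_3(K)$ be generated by*
$$a=(x,\,y,\,z+1),\qquad s=(x,\,y,\,xz),\qquad c=(y,\,z,\,x).$$

1. *$G$ is infinite and has no proper subgroup of finite index.*
2. *Every finite-dimensional linear representation of $G$, over any field, is trivial. So is every action of $G$ by automorphisms on a variety over any field.*
3. *$G$ is a quotient of a finitely presented group $\widetilde G$, independent of $K$, that has no nontrivial homomorphism to a torsion group, to an amenable group, or to a group with the Haagerup property. Consequently $G$ is not approximable by any of these three classes.*

So Questions 1 and 2 have negative answers for every $d\ge3$ and every field, and Question 3 has a positive answer. Since $c$ has order $3$, the group $G$ is not virtually torsion-free. Thus the analogue of Selberg's lemma fails in $\mathrm{Cr}_3(\mathbb Q)$.

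Dimension three is optimal for part (3).

**Theorem B.** *For any field $K$, the group $\mathrm{Cr}_d(K)$ is approximable by groups with the Haagerup property if and only if $d\le2$. Every homomorphism $\widetilde G\to \mathrm{Cr}_2(K)$ is trivial.*

The "if" direction is a combination of known facts. The next theorem shows that the failure of residual finiteness needs neither torsion nor real points of indeterminacy. A *birational diffeomorphism* is a birational map which, together with its inverse, is regular at every real point.

**Theorem C.**

1. *$\mathrm{Cr}_3(\mathbb Q)$ contains a finitely generated torsion-free group that is not residually finite.*
2. *There is an infinite finitely generated group of birational diffeomorphisms of the torus $\mathbb P^1(\mathbb R)^3$, defined over $\mathbb Q$, with no nontrivial finite quotient. In particular, this group acts faithfully by real-analytic diffeomorphisms on a closed 3-manifold.*

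Questions 1 and 2 for $d=2$ are not settled here; see [Lo] for a recent survey. We also do not claim that $G$ itself is finitely presented.

### The method

The starting point is a construction of Lee [Le]. He takes a solvable group of matrices over $\mathbb F_2[t^{\pm1}]$ on whose generators the substitution $t\mapsto t^n$ acts by power maps, and he adjoins this substitution as a new generator. For $|n|>1$ the resulting group is non-linear. It is still residually finite, by a theorem of Borisov and Sapir [BS] whose proof finds suitable periodic orbits over finite fields.

We apply Lee's construction to triangular matrices in two variables, using the monomial substitutions given by $\mathrm{SL}_2(\mathbb Z)$. These substitutions are invertible, so the extended group consists of birational maps. Moreover, *every* orbit of $\mathrm{SL}_2(\mathbb Z)$ on $(\overline{\mathbb F}_p^{\times})^2$ meets the curve $x=1$, because finite multiplicative subgroups of fields are cyclic. Once $x-1$ is inverted, no orbit over a finite field remains.

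Two classical ideas are also used. Obstructing residual finiteness by a module without finite quotients goes back to P. Hall [Ha]. The commutation argument that reduces everything to finitely many relations is Baumslag's [Ba].

## 2. Eleven relations

Consider elements $a,s,t,u,l,r$ of a group, subject to
$$
\begin{aligned}
&[s,t]=[s,u]=[t,u]=1,\\
&[a,\,sas^{-1}]=1,\qquad uau^{-1}=sas^{-1}a^{-1},\\
&[l,a]=[l,s]=1,\qquad ltl^{-1}=st,\\
&[r,a]=[r,t]=1,\qquad rsr^{-1}=st.
\end{aligned}
\tag{R}
$$

**Proposition 2.1.** *If six elements of a group satisfy (R) and $s$ has finite order, then $a=1$.*

*Proof.* For $v=(i,j)\in\mathbb Z^2$ put $a_v=(s^it^j)\,a\,(s^it^j)^{-1}$. Conjugation by $s$ and by $t$ translates the index by $(1,0)$ and by $(0,1)$. The relations give
$$
ua_vu^{-1}=a_{v+(1,0)}\,a_v^{-1},\qquad
la_{(i,j)}l^{-1}=a_{(i+j,\,j)},\qquad
ra_{(i,j)}r^{-1}=a_{(i,\,i+j)}.
\tag{1}
$$
The two shears in (1) generate $\mathrm{SL}_2(\mathbb Z)$. So for each $B\in \mathrm{SL}_2(\mathbb Z)$ there is $g_B\in\langle l,r\rangle$ with
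$$
g_B\,a_v\,g_B^{-1}=a_{Bv}\qquad\text{for all }v\in\mathbb Z^2. \tag{2}
$$

*Step 1: the elements $a_v$ commute.* Write $a_i=a_{(i,0)}$. We show by induction on $k\geq1$ that $a_i$ and $a_j$ commute whenever $|i-j|\le k$. The case $k=1$ follows from (R).

Assume the claim for $k$. Conjugating $[a_0,a_k]=1$ by $u$ shows that $a_1a_0^{-1}$ commutes with $a_{k+1}a_k^{-1}$. By the induction hypothesis, $a_1$ commutes with $a_{k+1}a_k^{-1}$. Hence so does $a_0$. Since $a_0$ commutes with $a_k$, it commutes with $a_{k+1}$. Conjugating by powers of $s$ completes the induction.

Every $v\in\mathbb Z^2$ has the form $B(k,0)$ with $B\in\mathrm{SL}_2(\mathbb Z)$ and $k\in\mathbb Z$. By (2), $a$ commutes with every $a_v$. Conjugating by $\langle s,t\rangle$ shows that all the $a_v$ commute with each other.

*Step 2: a ring.* Let $R=\mathbb Z[X^{\pm1},Y^{\pm1}]$. By Step 1, the rule $X^iY^j\mapsto a_{(i,j)}$ defines a homomorphism $\theta$ from the additive group of $R$ to the given group. Let $I$ be its kernel.

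Conjugation by $s^{\pm1}$ and $t^{\pm1}$ shows that $I$ is an ideal. By (2), $I$ is invariant under the monomial action of $\mathrm{SL}_2(\mathbb Z)$ on $R$. So $\mathrm{SL}_2(\mathbb Z)$ acts on $R/I$ by ring automorphisms.

By (1), we have $\theta((X-1)f)=u\,\theta(f)\,u^{-1}$ for all $f\in R$. Hence multiplication by $X-1$ is injective on $R/I$. Since $\mathrm{SL}_2(\mathbb Z)$ is transitive on primitive vectors, we obtain:
$$
\text{if }\gcd(i,j)=1,\text{ then multiplication by }X^iY^j-1\text{ is injective on }R/I. \tag{3}
$$

*Step 3: the ring is zero.* Suppose $s^n=1$ with $n\ge1$. Then $X^n-1\in I$, and by invariance $Y^n-1\in I$.

Suppose $R/I\neq0$. This ring is Noetherian, so it has a prime ideal $\mathfrak p$ that is the annihilator of a nonzero element. In the domain $(R/I)/\mathfrak p$, the images of $X$ and $Y$ generate a finite multiplicative group, which is therefore cyclic. Write these images as $\zeta^k$ and $\zeta^m$ with $k,m\ge1$, and let $e=\gcd(k,m)$. Then
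$$X^{m/e}\,Y^{-k/e}-1\in\mathfrak p .$$
This element annihilates a nonzero element of $R/I$, contradicting (3). Thus $I=R$, and $a=\theta(1)=1$. ∎

## 3. Proof of Theorem A

Products of maps denote composition. For $f\in K(x,y)$ and $g\in K(x,y)^\times$, put
$$A_f=(x,y,z+f),\qquad D_g=(x,y,gz).$$
We let $\lambda\in\mathrm{Cr}_2(K)$ act on $(x,y)$ and fix $z$. Then $A_fA_{f'}=A_{f+f'}$, $D_gD_{g'}=D_{gg'}$, and
$$
D_gA_fD_g^{-1}=A_{gf},\qquad
\lambda A_f\lambda^{-1}=A_{f\circ\lambda^{-1}},\qquad
\lambda D_g\lambda^{-1}=D_{g\circ\lambda^{-1}}.
\tag{4}
$$
It follows directly from (4) that the six maps
$$
a=A_1,\quad s=D_x,\quad t=D_y,\quad u=D_{x-1},\quad l=(x,\,y/x,\,z),\quad r=(x/y,\,y,\,z)
\tag{5}
$$
satisfy (R). Proposition 2.1 therefore already answers Question 1.

**Corollary 3.1.** *Let $\Gamma\subset\mathrm{Cr}_3(K)$ be generated by the maps (5). Every homomorphism from $\Gamma$ to a finite group kills the nontrivial element $a$.*

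To pass to $G$, we use two actions of $\Sigma=\mathrm{SL}_3(\mathbb Z)$. Write $(x_1,x_2,x_3)=(x,y,z)$. For $B\in\Sigma$, let $\mu(B)$ be the monomial map with coordinates $\prod_j x_j^{B_{ij}}$, and let $\nu(B)$ be the linear map with coordinates $\sum_jB_{ij}x_j$. Both $\mu$ and $\nu$ are homomorphisms $\Sigma\to\mathrm{Cr}_3(K)$, and $\mu$ is injective.

Let $E_{ij}$ be the elementary matrix with off-diagonal entry $1$ in position $(i,j)$. The group $\Sigma$ is finitely presented and perfect. It is generated by $E_{31},E_{23},E_{12}$, since their commutators give the other three elementary matrices.

The conjugates
$$s=(x,y,xz),\qquad csc^{-1}=(x,yz,z),\qquad c^2sc^{-2}=(xy,y,z)$$
are $\mu(E_{31}),\mu(E_{23}),\mu(E_{12})$. Hence $\mu(\Sigma)\subset G$, and in particular $t,l,r\in G$. Also $c^{-1}ac=(x+1,y,z)$, so (4) gives
$$
u=(c^{-1}ac)\,s\,(c^{-1}ac)^{-1}. \tag{6}
$$

Next put $e_k=c^k(sas^{-1})c^{-k}$. Then
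$$e_0=(x,y,z+x),\qquad e_1=(x,y+z,z),\qquad e_2=(x+y,y,z)$$
are $\nu(E_{31}),\nu(E_{23}),\nu(E_{12})$.

The map $c$ is both monomial and linear: $c=\mu(C)=\nu(C)$ for a permutation matrix $C\in\Sigma$. Fix a word $W$ with $W(E_{31},E_{23},E_{12})=C$. Applying $\nu$ gives
$$
c=W(e_0,e_1,e_2). \tag{7}
$$

**Definition of $\widetilde G$.** Regard $c,s,t,l,r$ as elements of $\Sigma$ by means of $\mu$. In the free product $\Sigma*\langle a\rangle$, with $\langle a\rangle$ infinite cyclic, define $u$ by (6) and put $e_k=c^k(sas^{-1})c^{-k}$. Let $\widetilde G$ be the quotient of this free product by the relations (R) and (7).

The group $\widetilde G$ is finitely presented and does not depend on $K$. The computations above give a surjection $\widetilde G\to G$.

**Proposition 3.2.** *If $\rho:\widetilde G\to Q$ is a homomorphism and $\rho(s)$ has finite order, then $\rho$ is trivial.*

*Proof.* Proposition 2.1 gives $\rho(a)=1$. Each $e_k$ is conjugate to $a$, so (7) gives $\rho(c)=1$. The three generators $s,\ csc^{-1},\ c^2sc^{-2}$ of $\Sigma$ then have the same image. So the image of $\Sigma$ is cyclic and perfect, hence trivial. ∎

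We need one standard fact about approximation.

**Lemma 3.3.** *If a finitely presented group has a nontrivial homomorphism to a group approximable by $\mathcal C$, then it has a nontrivial homomorphism to a member of $\mathcal C$.*

*Proof.* Let $\rho$ be the given homomorphism. Let $S$ consist of $1$ and the images under $\rho$ of the generators, of their inverses, and of all initial segments of the relators. Choose $\phi:S\to Q$ as in the definition of approximability. Then $\phi(1)=1$, and the assignment $g\mapsto\phi(\rho(g))$ on generators sends every relator to $1$. The resulting homomorphism is nontrivial because $\phi$ is injective. ∎

*Proof of Theorem A.* We begin with (3). Let $\rho:\widetilde G\to Q$ be a homomorphism.

If $Q$ is a torsion group, then $\rho$ is trivial by Proposition 3.2.

Suppose $Q$ has the Haagerup property. The group $\Sigma$ has property (T), so its affine isometric actions on Hilbert spaces have bounded orbits [BHV]. Its image in $Q$ is therefore finite, and Proposition 3.2 applies again.

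If $Q$ is amenable, then the image of $\rho$ is countable and amenable, so we are in the previous case.

The map $\widetilde G\to G$ is nontrivial. By Lemma 3.3, $G$ is not approximable by any of the three classes. This proves (3).

In particular, $G$ has no nontrivial finite quotient, and hence no proper subgroup of finite index. It is infinite because $s^n=(x,y,x^nz)$. This proves (1).

The image of $G$ in a general linear group, or in the automorphism group of a variety, is finitely generated. It is thus residually finite by [Ma] and [BL], and so it is trivial by (1). This proves (2). ∎

## 4. Proof of Theorem B

Approximability passes to subgroups, so Theorem A(3) handles $d\ge3$. For $d\le 2$ it suffices to treat $d=2$. We use three known results.

- For every field $K$, the group $\mathrm{Cr}_2(K)$ is approximable by the groups $\mathrm{Cr}_2(F)$ with $F$ a finite field [Co1, Proposition 2.2].
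- The group $\mathrm{Cr}_2(\overline F)$ acts by isometries on an infinite-dimensional real hyperbolic space, with a base point $o$ such that $\cosh \operatorname{dist}(o,go)=\deg g$ [Ca, §4].
- The distance on a real hyperbolic space is a kernel conditionally of negative type [FH]. This includes the infinite-dimensional case, since every finite set lies in a finite-dimensional hyperbolic subspace.

If $F$ is finite, then $\mathrm{Cr}_2(F)$ has only finitely many elements of each degree. Hence $g\mapsto\operatorname{dist}(o,go)$ is a proper function, conditionally of negative type, on $\mathrm{Cr}_2(F)$. So $\mathrm{Cr}_2(F)$ has the Haagerup property [CCJJV], and $\mathrm{Cr}_2(K)$ is approximable by such groups.

Finally, Lemma 3.3 and Theorem A(3) show that every homomorphism $\widetilde G\to\mathrm{Cr}_2(K)$ is trivial. ∎

## 5. Proof of Theorem C

### 5.1. A torsion-free example

Take $K=\mathbb Q$. Subgroups of finite index in the group $\Gamma$ of Corollary 3.1 are finitely generated and not residually finite. So it suffices to show that $\Gamma$ is virtually torsion-free.

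For $v=(i,j)$ write $m_v=x^iy^j$. Let $V\subset\mathbb Q(x,y)^\times$ be generated by $x$, $y$ and all $m_v-1$ with $v$ primitive. By (4), $\Gamma$ is contained in
$$\widehat\Gamma=\mathbb Q(x,y)\rtimes\bigl(V\rtimes\mathrm{SL}_2(\mathbb Z)\bigr).$$
Here the three factors act by the maps $A_f$, the maps $D_g$, and monomial maps in $x,y$.

Choose a set $T\subset\mathbb F_3^2\setminus\{0\}$ containing exactly one vector from each pair $\pm w$. Let $V^+$ be generated by $x$, $y$ and those $m_v-1$ for which $v$ is primitive and $v\bmod3\in T$.

These elements $m_v-1$ are pairwise non-associate primes of $\mathbb Q[x^{\pm1},y^{\pm1}]$. So $V^+$ is free abelian. Since $m_{-v}-1=-m_v^{-1}(m_v-1)$, we have $V=\pm V^+$. Also $V^+$ is invariant under the level-3 congruence subgroup $\Delta\subset\mathrm{SL}_2(\mathbb Z)$, which is torsion-free. Hence $\mathbb Q(x,y)\rtimes(V^+\rtimes\Delta)$ is a torsion-free subgroup of finite index in $\widehat\Gamma$. This proves Theorem C(1). ∎

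### 5.2. Orbits over finite fields

The monomial shears are not regular on $\mathbb P^1(\mathbb R)^2$. For part (2) we therefore need other substitutions, and a curve without real points that meets all their orbits over finite fields. Put
$$\Phi(x,y)=(1+x^2)\bigl((1+x^2)(1+y^2)+1\bigr).$$

**Lemma 5.1.** *Let $p>50$ be prime and let $\Omega\subset\overline{\mathbb F}_p^{\,2}$ be nonempty. Suppose that for every $(\xi,\eta)\in\Omega$,*
$$(\xi+e,\eta)\in\Omega\ \text{ for all }e\in\mathbb F_p(\eta),\qquad(\xi,\eta+e)\in\Omega\ \text{ for all }e\in\mathbb F_p(\xi).$$
*Then $\Omega$ contains a zero of $\Phi$.*

*Proof.* Take $(\xi_0,\eta_0)\in\Omega$. Put $F=\mathbb F_p(\xi_0,\eta_0)$ and $F_0=\mathbb F_p(\xi_0)$, with $|F|=q$ and $|F_0|=p^k$. Call $\eta$ a *generator* if $\mathbb F_p(\eta)=F$.

We first find $e\in F_0$ such that $\eta_0+e$ is a generator. Let $L$ be a maximal proper subfield of $F$. It is determined by the prime $\ell=[F:L]$. Consider the set $\{e\in F_0:\eta_0+e\in L\}$.

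- If $F_0\subset L$, this set is empty, since $\xi_0$ and $\eta_0$ generate $F$.
- Otherwise $F_0L=F$, so $[F_0:F_0\cap L]=\ell$. The set is then empty or a coset of $F_0\cap L$, and has at most $p^{k/\ell}$ elements.

Altogether at most $\sum_{1\le j\le k/2}p^j<p^k$ values of $e$ are excluded. So there is a generator $\eta_1$ with $(\xi_0,\eta_1)\in\Omega$.

Moving the first coordinate gives $(\eta_1,\eta_1)\in\Omega$. Moving the second coordinate and then the first shows that
$$(\xi,\eta)\in\Omega\quad\text{for every }\xi\in F\text{ and every generator }\eta. \tag{8}$$
If $-1$ is a square in $F$, then (8) gives a zero of $\Phi$. So assume it is not.

Let $\psi$ be the quadratic character of $F$, with $\psi(0)=0$. The polynomial $P(y)=(y^2+1)(y^2+2)$ has four distinct roots. Weil's bound [LN, Theorem 5.41] gives
$$\Bigl|\sum_{\eta\in F}\psi(P(\eta))\Bigr|\le3\sqrt q .$$
Fewer than $2\sqrt q$ elements of $F$ lie in proper subfields. If $\psi(P(\eta))=1$ for every generator $\eta$, the sum would exceed $q-4\sqrt q$. This is larger than $3\sqrt q$ because $q>49$.

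Hence some generator $\eta$ has $\psi(P(\eta))\ne1$. As $-1$ is not a square, we have $\eta^2+1\neq 0$, and there is $\xi\in F$ with
$$\xi^2=-\frac{\eta^2+2}{\eta^2+1}.$$
Then $(1+\xi^2)(1+\eta^2)+1=0$, and $(\xi,\eta)\in\Omega$ by (8). ∎

### 5.3. The group of birational diffeomorphisms

Put $N=50!$ and
$$\alpha(x)=\frac1{1+x^2},\qquad\beta(x)=\frac{x}{1+x^2},\qquad h=1+\alpha(x)\alpha(y).$$
Define the finite sets
$$S(x)=\{N,\ 2\pm\alpha(x),\ 2\pm\beta(x)\},\qquad S(x,y)=S(x)\cup S(y)\cup\{h\}.$$
Every function in $S(x,y)$ is regular and positive on $\mathbb P^1(\mathbb R)^2$. So the following maps, which fix $x$ and $y$, are birational diffeomorphisms of $\mathbb P^1(\mathbb R)^3$:
$$z\mapsto z+1,\qquad z\mapsto-1/z,\qquad z\mapsto f^2z\quad(f\in S(x,y)). \tag{9}$$
Let $H$ be generated by the maps (9) and their conjugates under permutations of the three coordinates. It is finitely generated and infinite. We show that it has no nontrivial finite quotient.

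Let $\Lambda\subset H$ be generated by
$$x\mapsto x+1,\qquad x\mapsto-1/x,\qquad x\mapsto f^2x\quad(f\in S(y)),$$
and by the same maps with $x$ and $y$ exchanged. Thus $\Lambda\subset\mathrm{Cr}_2(\mathbb Q)$.

The ring generated by $\{f^{\pm2}:f\in S(y)\}$ contains $N^{-2}$, hence $1/8$. It therefore contains $\alpha(y)$ and $\beta(y)$, by the identity $(2+w)^2-(2-w)^2=8w$. Conjugating and composing translations as in (4), we get
$$(x+g(y),\,y)\in\Lambda\qquad\text{for all }g\in\mathbb Z[\alpha(y),\beta(y)]. \tag{10}$$
The same holds with $x$ and $y$ exchanged.

Let $U\subset\mathbb Q(x,y)^\times$ be the group generated by the functions $(f\circ\lambda)^2$, for $f\in S(x,y)$ and $\lambda\in\Lambda$. Let $\mathcal R$ be the $\mathbb Z$-span of $U$. This is a $\Lambda$-invariant ring. By the previous paragraph it contains $\alpha(x),\beta(x),\alpha(y),\beta(y)$, and hence all of $S(x,y)$. Each $f\in S(x,y)$ is a unit of $\mathcal R$, since $f^{-1}=f\cdot f^{-2}$. By (4), $H$ contains $D_g$ for all $g\in U$, and $A_f$ for all $f\in \mathcal R$.

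**Lemma 5.2.** *The ring $\mathcal R$ has no proper ideal of finite index.*

*Proof.* Otherwise there is a ring homomorphism $\chi_0:\mathcal R\to\overline{\mathbb F}_p$ for some prime $p$. Since $N$ is a unit, $p>50$.

The substitution $x\mapsto-1/x$ preserves $\mathcal R$, fixes $\alpha(y)$, and sends $\alpha(x)$ to $1-\alpha(x)$. Composing $\chi_0$ with this substitution and its analogue for $y$ if necessary, we may assume $\chi_0(\alpha(x)\alpha(y))\ne0$. Then $\chi_0$ extends to
$$\mathcal R'=\mathcal R\bigl[(\alpha(x)\alpha(y))^{-1}\bigr]=\mathcal R[x,y].$$
The two rings are equal because $x=\beta(x)/\alpha(x)$ and $\alpha(x)^{-1}=1+x^2$, and likewise for $y$. So the set
$$\Omega=\{(\chi(x),\chi(y))\ :\ \chi:\mathcal R'\to\overline{\mathbb F}_p\text{ a ring homomorphism}\}$$
is nonempty.

We check the hypothesis of Lemma 5.1. Let $\chi$ give the point $(\xi,\eta)$, and let $e\in\mathbb F_p(\eta)$. The image of $\mathbb Z[\alpha(y),\beta(y)]$ under $\chi$ is a finite field containing $\eta$. So $e=\chi(g)$ for some $g\in\mathbb Z[\alpha(y),\beta(y)]$. By (10), the substitution $(x,y)\mapsto(x+g(y),y)$ preserves $\mathcal R$. Since $g\in \mathcal R$, it also preserves $\mathcal R[x,y]$. Composing $\chi$ with it shows that $(\xi+e,\eta)\in\Omega$. The other condition follows by symmetry.

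Thus $\Omega$ contains a zero of $\Phi$. But $\Phi=\alpha(x)^{-2}\alpha(y)^{-1}h$ is a unit of $\mathcal R'$, a contradiction. ∎

*Proof of Theorem C(2).* Let $\rho$ be a homomorphism from $H$ to a finite group. The set $\{f\in\mathcal R:\rho(A_f)=1\}$ is an additive subgroup of finite index in $\mathcal R$. By (4) it is stable under multiplication by $U$, so it is an ideal. By Lemma 5.2 it equals $\mathcal R$.

So $\rho$ kills the Möbius transformations of $z$ given by upper elementary matrices over $\mathcal R$. Conjugating by $z\mapsto-1/z$ shows that those given by lower elementary matrices also lie in $\ker\rho$. For a unit $f$ of $\mathcal R$, we have
$$
\begin{pmatrix}1&f\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-f^{-1}&1\end{pmatrix}
\begin{pmatrix}1&f\\0&1\end{pmatrix}
=\begin{pmatrix}0&f\\-f^{-1}&0\end{pmatrix}.
$$
Hence $\rho$ kills $z\mapsto-f^2/z$. Taking $f=1$ and $f\in S(x,y)$, and composing, we see that $\rho$ kills all the maps (9).

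The definition of $H$ is symmetric in the three coordinates. The same argument therefore applies to the remaining generators, and $\rho$ is trivial. ∎
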